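\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\lev}{\mathcal L}
\newcommand{\SO}[1]{\mathsf{SO}(#1)}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\title{M\"unzner's theorem in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The geodesics in the leaf space of a singular Riemannian foliation of a unit
sphere have a least common period $2\pi/k$. In codimension one, M\"unzner's
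theorem says that $k\in\{1,2,3,4,6\}$. We prove that $k$ divides $8$ in every
higher codimension. For leaf spaces with boundary, we also recover the algebra
of basic polynomials from a single slice and bound the diameter from below.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a singular Riemannian foliation with closed leaves of the unit
sphere $S^n$, $n\geq2$, and let $X$ be its leaf space, of dimension $m\geq1$.
If the leaves are the orbits of a group, then $X$ cannot be very small. The
infimum of its curvatures is at most $4$~\cite{GL}, the actions for which this
infimum exceeds $1$ are listed in~\cite{G}, and $\diam X$ has a universal
positive lower bound~\cite{GLLM}. All three results rely on classification
theorems. It is asked in~\cite{GL} and~\cite{GLLM} whether such bounds hold
for foliations.

For $m=1$ the size of $X$ is controlled by M\"unzner's theorem~\cite{Mu}: an
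isoparametric hypersurface has $g=1$, $2$, $3$, $4$ or $6$ distinct principal
curvatures. The number $g$ has a meaning in every codimension. Since great
circles are closed, the projections to $X$ of the unit speed horizontal
geodesics have a least common period $2\pi/k$, with $k$ a positive integer. We
call it the \emph{period} of $X$. If $m=1$, then $k=g$. Our main result is the
following.

\begin{thm}\label{main}
Let $X$ be the leaf space of a singular Riemannian foliation of a unit sphere
with closed leaves, and suppose $\dim X\geq2$. Then the period of $X$ is
$2\pi/k$ with $k\in\{1,2,4,8\}$. Moreover, the greatest common divisor of the
degrees of the basic spherical harmonics divides $8$.
\end{thm}

No assumption is made on the singularities of $X$ or on homogeneity. The
values $k=1$, $2$, $4$ occur (subsection~\ref{periods}); we do not know whether
$8$ does. The Hopf fibrations and the Clifford foliations~\cite{R} reach
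curvature $4$ by halving all lengths, the period included. Shrinking by larger
and larger factors would be the most direct way to violate both the curvature
and the diameter bounds. Theorem~\ref{main} rules this out.

Our second result extends the algebraic half of M\"unzner's work, which relates
the degree of the defining polynomial to the dimension. Let $A$ be the graded
algebra of basic polynomials on $\R^{n+1}$, and let $r^2\in A$ be the squared
norm. For $x\in S^n$, let $N_x\subset T_xS^n$ be the normal space to the leaf,
and let $A_x$ be the algebra of basic polynomials of the slice $N_x$. For an
action of a connected group $G$ these algebras are $\R[\R^{n+1}]^G$ and
$\R[N_x]^{G_x}$.

\begin{thm}\label{center}
Suppose $\partial X\neq\varnothing$. Then the ideal of basic polynomials
vanishing on the cone over $\partial X$ has a homogeneous generator $\delta$,
and the maximum of $|\delta|$ on $S^n$ is attained along a single leaf. For $x$
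in that leaf, consider the symmetric operator
\[ \Theta=-\frac1{\deg\delta}\,\Hess_x\log|\delta|\quad\text{on }N_x. \]
\begin{itemize}
\item[(i)] The eigenvalues of $\Theta$ are positive integers, and
$\tr\Theta\leq n-1$.
\item[(ii)] Give degree $d$ to the linear forms on the $d$-eigenspace of
$\Theta$. Then there is an isomorphism of graded algebras
$A\cong\R[r^2]\otimes A_x$.
\end{itemize}
\end{thm}

As $\delta(x)\neq0$, the leaf space of the slice at $x$ has no boundary. So the
structure of $A$ is reduced in one step to the case without boundary. This
applies even to representations, such as the spin representation of
$\mathsf{Spin}(11)$, whose orbit space has boundary but which admit no reduction
in the metric sense~\cite{GKW}.

\begin{cor}\label{diameter}
Suppose $\partial X\neq\varnothing$. Then some basic polynomial of degree at
most $2(n-1)/m$ is non-constant on $S^n$. If $c$ is the codimension of any leaf,
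then
\[ \diam X\geq\frac{c}{4n}. \]
\end{cor}

For instance, if $X$ has boundary and one leaf has dimension at most $0.9\,n$,
then $\diam X\geq1/40$. We do not settle the questions of~\cite{GL}
and~\cite{GLLM} in general. For leaf spaces with boundary, the second one is
reduced by Corollary~\ref{diameter} to finding a leaf whose codimension is a
definite fraction of $n$.

The proof of Theorem~\ref{main} uses the Pontryagin--Chas--Sullivan product on
the homology of the space of paths from a principal leaf to itself. The short
period produces an element of this algebra which is central up to terms of
smaller length. On the other hand, the algebra is a matrix algebra over
$H_*(\Omega S^n)$, and this restricts the degree of such an element. The
Morse-theoretic tools come from the work of Goresky--Hingston~\cite{GH} and
Hingston--Oancea~\cite{HO} on manifolds all of whose geodesics are closed.

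Theorem~\ref{center} has several antecedents. For coregular representations,
Sartori and Talamini~\cite{ST} found generators whose gradients are orthogonal
to that of $\delta$, as well as the uniqueness of the maximum; this corresponds
to subsection~\ref{derivation}. For isoparametric submanifolds, the vector field
used there is closely related to the mean curvature flow studied by Liu and
Terng~\cite{LiT}. For Coxeter groups, the relation between the Hessian and the
degrees is known from Calogero--Moser systems~\cite{CS}. The new points are the
identification with an arbitrary slice algebra, and the bound on the trace for
all foliations.

\section{Preliminaries}

\subsection{Spherical leaf spaces}\label{leafspaces}
Leaves are connected. Denote the projection by $\sigma:S^n\to X$ and put
$\ell=n-m$. The principal leaves fill an open dense set, on which $\sigma$ is a
Riemannian submersion onto a manifold $X_0$. Their mean curvature is
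basic~\cite[\S2]{LR}. A horizontal geodesic through a principal leaf meets
non-principal leaves only at isolated times.

Let $p\in X_0$ and $L=\sigma^{-1}(p)$. Horizontal lifting identifies the normal
bundle of $L$ with $L\times T_pX_0$; in particular, $L$ is orientable. Two
geodesics normal to a leaf which have the same projection for small positive
times have the same projection for all times~\cite[Proposition~4.3]{LT}. Hence
\[ e_p(w):=\sigma(\exp_xw),\qquad w\in T_pX_0, \]
does not depend on $x\in L$. If $e_p(w)\in X_0$, then $x\mapsto\exp_xw$ is a
diffeomorphism from $L$ onto the leaf over $e_p(w)$. Its inverse is obtained by
running the geodesics backwards.

\subsection{Basic polynomials and slices}\label{basic}
Extend $\F$ to $V=\R^{n+1}$ by homotheties. We use the following facts
from~\cite{LR}. Averaging over the principal leaves defines an operator
$f\mapsto[f]$ on smooth functions. It commutes with the Laplacian and preserves
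the homogeneous polynomials of each degree. The algebra $A$ is finitely
generated, and its generators map $V/\F$ homeomorphically onto a semialgebraic
set. It follows that $A$ has Krull dimension $m+1$, and that it is closed under
$\Delta$ and under $(f,h)\mapsto\langle\nabla f,\nabla h\rangle$. A polynomial
which is a quotient of basic polynomials is basic, so $A$ is normal.

Fix $x\in S^n$. The intersections of the leaves with a small normal disk at $x$
define a homothety-invariant partition of $N_x$, whose members may be
disconnected. By definition, $A_x$ consists of the polynomials that are constant
on them. According to the slice theorem~\cite[\S3]{MR}, restriction to the disk
identifies the smooth basic functions on a tube around the leaf with those on
the disk. Let $\hat A_x$ be the completion of $A_x$ with respect to the usual
degree.

\begin{lem}\label{jets}
The Taylor expansion of $f\circ\exp_x|_{N_x}$ defines a homomorphism
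$A\to\hat A_x$ which is surjective modulo terms of any given order. The order of
the series is the order of vanishing of $f|_{S^n}$ along the leaf through $x$.
\end{lem}

\begin{proof}
The homogeneous terms of the series are basic by homothety invariance. The
assertion on the order holds because every nearby leaf meets the disk. Any
element of $A_x$ is the series of a smooth basic function on $S^n$, by the slice
theorem and a radial cut-off. The expansion of that function in spherical
harmonics converges in $C^\infty$, and its terms are basic. So the image of $A$
is dense in each of the finite-dimensional spaces of jets.
\end{proof}

\subsection{Paths between leaves}\label{paths}
Homology has rational coefficients. For oriented principal leaves $L$, $L'$, let
$P(L,L')$ be the Hilbert manifold of $H^1$-paths $c:[0,1]\to S^n$ from $L$ to
$L'$. The \emph{level} of $c$ is $\lev(c)=(\int|\dot c|^2)^{1/2}$. The critical
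points of the energy $\lev^2$ are the horizontal geodesics, and their level is
their length. For $-\infty\leq a<b\leq\infty$ put
\[ W^{a,b}_d(L,L')=H_{d+\ell}\bigl(\{\lev<b\},\{\lev<a\}\bigr),\qquad
W=W^{-\infty,\infty}. \]
Degrees always refer to $d$. If $t$ is an isolated critical value, put
$\G_t=W^{t-\epsilon,t+\epsilon}$ for small $\epsilon>0$.

The Gysin map for the diagonal of $L'\times L'$, followed by concatenation at
the time that makes $\lev$ additive, defines a product
\[ W^{a,b}_d(L,L')\otimes W^{a',b'}_{d'}(L',L'')\longrightarrow
W^{\max(a+b',\,a'+b),\;b+b'}_{d+d'}(L,L''). \]
With the usual signs it is associative, it is natural in the levels, and it
satisfies the Leibniz rule for connecting homomorphisms. The constant paths give
the unit. If one factor is represented by an oriented manifold which fibers over
$L'$, the product is represented by the fiber product. See~\cite{HO} for this
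product, \cite[\S5]{GH} for its filtered form, and~\cite{HW} for the
construction on chains and the signs. The last two references treat loops, and
the constructions for paths are the same.

\begin{lem}\label{matrix}
Let $\theta\in W_d(L,L)$. If $\theta$ is not nilpotent and
$\ad\theta:u\mapsto\theta u-u\theta$ is locally nilpotent on $W(L,L)$, then
$n-1$ divides $d$.
\end{lem}

\begin{proof}
A contraction of $L$ in $S^n$ gives a fiber homotopy equivalence
$P(L,L)\simeq L\times\Omega S^n\times L$ over $L\times L$. Up to homotopy,
concatenation becomes $(x,\alpha,y)(y,\beta,y')=(x,\alpha\beta,y')$. By the
K\"unneth formula and Poincar\'e duality, $W(L,L)$ is therefore a graded tensor
product of algebras (compare~\cite{S}):
\begin{equation}\label{W}
W(L,L)\cong\End(H_*(L))\otimes\Q[z],\qquad\deg z=n-1.
\end{equation}
The element $z^2$ is central, the algebra $\bar W=(W\otimes\C)/(z^2-1)$ is
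finite-dimensional, and each $W_d$ injects into $\bar W$. Let $\theta_s$ be the
semisimple part of $\theta$ in $\bar W$. It is non-zero because $\theta$ is not
nilpotent. It is central because $\ad\theta_s$ is the semisimple part of
$\ad\theta$.

Put $\omega=e^{2\pi i/(n-1)}$. Multiplying the elements of each degree $j$ by
$\omega^j$ defines an automorphism of $\bar W$. By~\eqref{W} it is inner: it is
conjugation by the operator acting as $\omega^j$ on $H_j(L)$. So it fixes
$\theta_s$. It also multiplies $\theta$, and hence $\theta_s$, by $\omega^d$.
Thus $\omega^d=1$.
\end{proof}

\subsection{Completing manifolds}
Suppose the critical set at an isolated level $t$ is a union of nondegenerate
closed connected manifolds $C$. Then $\G_t$ is the sum of the suitably shifted
groups $H_*(C;o_C)$, where $o_C$ is the orientation system of the negative
bundle of $C$. We recall the following standard fact (compare~\cite{HO}).

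\begin{lem}\label{completing}
Let $Y$ be a compact manifold of dimension $\dim C+\ind C$, immersed in
$\{\lev\leq t\}$, with $\partial Y$ in $\{\lev<t\}$. Suppose the critical points
of level $t$ in $Y$ form a submanifold $C'$ which is mapped diffeomorphically
onto $C$. Then the normal bundle of $C'$ in $Y$ is isomorphic to the negative
bundle of $C$, and $H_*(Y,\partial Y)\to\G_t$ is the restriction to
$H_*(Y,Y\setminus C')$ followed by the Thom isomorphism onto $H_*(C;o_C)$.
\end{lem}

\begin{proof}
Along $C'$ the Hessian of the energy is non-positive on $TY$. So $TY/TC'$
projects injectively to the negative bundle, and bijectively by dimension. A
short negative gradient flow moves $Y\setminus C'$ below the level $t$. The
claim now follows from the Morse--Bott lemma.
\end{proof}

\section{Some examples}

\subsection{Isoparametric hypersurfaces}
Let $F$ be a Cartan--M\"unzner polynomial of degree $g$. Then $X$ is an interval
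of length $\pi/g$, with period $2\pi/g$. Here $\delta=r^{2g}-F^2$, the leaf in
Theorem~\ref{center} is $\{F=0\}$, and $\Theta=g$. Part~(ii) says that
$A=\R[r^2,F]$.

\subsection{Periods}\label{periods}
The foliation by points has $k=1$, and the Hopf fibrations have $k=2$. A
Clifford system on a sufficiently large module defines a quadratic map
$P:S^n\to\R^4=\R^2\oplus\R^2$, whose fibers form a foliation with a hemisphere
of radius $1/2$ as leaf space~\cite{R}. Write $P=(P',P'')$. The level sets of
$(|P'|,|P''|)$ form a composed foliation whose leaf space is
$S^2(1/2)/\Z_2^3$. Since $\Z_2^3$ contains the antipodal map, this example has
$k=4$.

\subsection{Matrices}
Let $\SO b$ act on the traceless symmetric matrices, $b\geq3$. The leaf in
Theorem~\ref{center} is principal, and $\Theta$ has eigenvalues $3,\dots,b$.
Their sum is $n-1$, so the bound in~(i) is sharp.

Now let $\SO a\times H$ act on real $a\times b$ matrices $y$, where $a>b$. Assume
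that $H\subset\SO b$ is closed and connected, and that its orbit space on
$\mathrm{Sym}^2_0\R^b$ has no boundary. Then $\delta=\det(y^ty)$, the maximal
leaf is a Stiefel manifold, $\Theta=2$, and $A_x=\R[\mathrm{Sym}^2_0\R^b]^H$.
Thus the maximal leaf can be singular, and $A_x$ need not be a polynomial ring.

\section{The period}

In this section we prove Theorem~\ref{main}. Let $m\geq2$, and let $T=2\pi/k$ be
the period of $X$. Fix a principal leaf $L=\sigma^{-1}(p)$.

\subsection{Critical manifolds}\label{critical}
The geodesic flow at time $T$ restricts to a diffeomorphism of the unit normal
bundle $L\times S^{m-1}$ of the form
\[ \varphi(x,v)=(h_v(x),v). \]
Running geodesics backwards shows that $h_{-v}=h_v^{-1}$. Since $S^{m-1}$ is
connected,
\begin{equation}\label{isotopy}
h_v^2\text{ is isotopic to the identity of }L.
\end{equation}

The critical values of $\lev$ on $P(L,L)$ form a $T$-periodic subset of
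$[0,\infty)$. It is discrete, because the cosines of its elements are critical
values of $\langle x,y\rangle$ on the real algebraic manifold $L\times L$.

Consider a critical point of $P(L,L')$, where $L'$ is any principal leaf. Moving
the initial point along $L$ gives null vectors of the Hessian whose final values
span the tangent space of $L'$. So the index can be computed with the final
point held fixed. It is then the number of focal points of $L$ in the interior
of the geodesic, counted with multiplicity. Each half-open interval of length
$\pi$ contains $n-1$ focal points. Hence a critical point $\gamma$ of level $t$
satisfies
\begin{equation}\label{index}
|\ind\gamma-(n-1)t/\pi|\leq n-1.
\end{equation}

For $j\geq1$, the critical set $C_j$ of $P(L,L)$ at level $jT$ is the whole unit
normal bundle. It is connected. It is nondegenerate, because the normal
$L$-Jacobi fields along a geodesic form a space of dimension $n-1=\dim C_j$. In
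particular its index is constant.

As $\varphi$ preserves the unit normal bundle, translation by $T$ takes
$L$-Jacobi fields to $L$-Jacobi fields, and $T$ is a focal time of multiplicity
$m-1$. So the number $D$ of focal points in $(0,T]$ is the same for all normal
geodesics, and
\begin{equation}\label{D}
kD=2(n-1),\qquad \ind C_j=jD-(m-1).
\end{equation}
Let $\nu_j$ be the negative bundle of $C_j$, and let $K_j\subset P(L,L)$ be a
small negative disk bundle. It has dimension $\ell+jD$. By the remark on null
vectors, its disks can be chosen to consist of paths with fixed final point, or
with fixed initial point. In fiber products we choose the version which fibers
over the common leaf.

\subsection{The class $\tau$}

\begin{lem}
The manifold $K_2$ is orientable.
\end{lem}

\begin{proof}
Concatenation maps $K_1\times_LK_1$ into $\{\lev\leq2T\}$, and
Lemma~\ref{completing} applies with $C'=\{(\xi,\varphi\xi):\xi\in C_1\}$. It gives
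\[ \nu_2\cong\nu_1\oplus\varphi^*\nu_1\oplus TS^{m-1}. \]
Reversal of paths preserves $\nu_1$ and acts on $C_1$ as $\alpha\circ\varphi$,
where $\alpha(x,v)=(x,-v)$. Since $\alpha$ acts trivially on
$H^1(L\times S^{m-1};\Z_2)$, we get $\varphi^*w_1(\nu_1)=w_1(\nu_1)$. Hence
$w_1(\nu_2)=0$. The base $C_2$ is orientable as well.
\end{proof}

Define
\[ \tau=\tau_L:=[K_2]^2\in\G_{4T}(L,L). \]
This class has degree $4D$ and does not depend on the orientation of $K_2$.

\subsection{Generic end leaves}
Call $L'=\sigma^{-1}(p')$ \emph{generic} if $p'\in X_0\setminus\{p\}$ is a
regular value of $e_p$. By Sard's theorem, such points $p'$ are dense. For
generic $L'$, the critical set of $P(L,L')$ is the union of the manifolds
$C_w\cong L$ of geodesics $s\mapsto\exp_x(sw)$, where $w$ runs over the discrete
set $e_p^{-1}(p')$. The final points are not focal, so each $C_w$ is
nondegenerate.

\begin{lem}\label{generic}
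Let $L'$ be generic and $t>0$. Then $u\mapsto\tau_Lu$ is an isomorphism
$\G_t(L,L')\to\G_{t+4T}(L,L')$, and $\tau_Lu=u\tau_{L'}$ for all
$u\in\G_t(L,L')$.
\end{lem}

\begin{proof}
The correspondence $w=tv\mapsto w^+=(t+2T)v$, where $|v|=1$, is a bijection
between the critical manifolds of levels $t$ and $t+2T$. By
subsection~\ref{critical}, $\ind C_{w^+}=\ind C_w+2D$.

Let $K_w$ be a negative disk bundle of $C_w$, and let $Y=K_2\times_LK_w$.
Concatenation at the fixed time $2T/(2T+t)$ embeds $Y$ into
$\{\lev\leq t+2T\}$, with boundary below that level. This map is homotopic to
the concatenation used in the product, through maps which do not raise the
energy. The critical points of level $t+2T$ in $Y$ are the unbroken geodesics.
They form a section of the bundle $Y\to C_w$, and this section is mapped
diffeomorphically onto $C_{w^+}$. Also $\dim Y=\ell+\ind C_{w^+}$.

Pulling a class back to the total space of a bundle and then intersecting it
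with a section is the identity, up to sign. So Lemma~\ref{completing} shows that
left multiplication by $[K_2]$ is an isomorphism
\[ \lambda_0:H_*(C_w;o_{C_w})\to H_*(C_{w^+};o_{C_{w^+}}). \]
Up to a sign in each degree, it is induced by the diffeomorphism which prolongs
geodesics backwards by $2T$, covered by an isomorphism of orientation systems.

In the same way, right multiplication $\rho_0$ by the corresponding class of
$L'$ is induced by prolonging geodesics forwards. Note here that $L$ and $L'$
have the same $D$, by~\eqref{D}. In terms of initial points, the two
diffeomorphisms are $h_v^{-2}$ and the identity. By~\eqref{isotopy} and the
connectedness of $L$, the map $\psi=\rho_0^{-1}\lambda_0$ is $\pm1$ on each
$H_i(C_w;o_{C_w})$. Left and right multiplications commute, so
$\lambda_0^2=\lambda_0\rho_0\psi=\rho_0^2\psi^2=\rho_0^2$.
\end{proof}

\subsection{Equal end leaves}
The critical sets of $P(L,L)$ other than the $C_j$ may be degenerate. We handle
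them by moving one end. Let $\G=\bigoplus_t\G_t(L,L)$.

\begin{lem}\label{graded}
\begin{enumerate}
\item[(a)] There is a constant $c_0$ such that $\G_t$ is concentrated in degrees
$d$ with $|d-(n-1)t/\pi|\leq c_0$.
\item[(b)] For $t>0$, left multiplication by $\tau$ is an isomorphism
$\G_t\to\G_{t+4T}$.
\item[(c)] The operator $\ad\tau$ is locally nilpotent on $\G$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\epsilon>0$ such that $10\epsilon$ is smaller than the injectivity radius
of $X_0$ at $p$ and than the gaps between the critical values of $P(L,L)$.
Choose a generic $L'$ at distance $s<\epsilon/10$ from $L$, so close that every
critical value of $P(L,L')$ is within $\epsilon$ of one of $P(L,L)$. This is
possible by compactness and periodicity. For a critical value $t$ of $P(L,L)$,
put
\[ \G_t'=W^{t-2\epsilon,\,t+2\epsilon}(L,L'). \]
This group does not change if the bounds are moved by less than $\epsilon$. It
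is filtered by the critical levels of $P(L,L')$ near $t$, whose number is
bounded independently of $t$.

Let $\eta\in W_0^{-\infty,2s}(L,L')$ be the class of the family of shortest
segments from $L$ to $L'$, and let $\eta'$ be the class of the reversed family.
With suitable orientations, $\eta\eta'$ and $\eta'\eta$ equal the units below
the level $4s$. Hence $u\mapsto u\eta$ is an isomorphism $\G_t\to\G_t'$. It
commutes with left multiplication by $\tau$. Now (a) follows from~\eqref{index},
and (b) follows from Lemma~\ref{generic} and the five lemma.

We claim that $\tau_L\eta=\eta\tau_{L'}$ in $\G_{4T}'$. By periodicity and the
choice of $\epsilon$, the only critical levels involved are $4T\pm s$. The two
classes agree at the level $4T+s$ by Lemma~\ref{generic}. The homology at the
level $4T-s$ lies in degrees at most $\ind C_4=4D-(m-1)$, whereas the two
classes have degree $4D$. This proves the claim.

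For $u\in\G_t$ we obtain
\[ (\tau u-u\tau)\eta=\tau_L(u\eta)-(u\eta)\tau_{L'}. \]
By Lemma~\ref{generic}, the operator on the right sends a class of level at most
$t'$ to a class of level strictly less than $t'+4T$. The filtrations have
bounded length, so a power of this operator is zero. This is (c).
\end{proof}

\subsection{A power of $\tau$ is a cycle}

\begin{lem}\label{cycle}
For some $j\equiv1\pmod k$, the class $\tau^j$ is the image of a class
$\theta\in W^{-\infty,\,4jT+\epsilon}(L,L)$, where $\epsilon>0$ is arbitrarily
small.
\end{lem}

\begin{proof}
Consider the multiplicative spectral sequence of the level filtration. It starts
at $\G$, and its differential $d^a$ lowers the level by $a>0$ and the degree by
one. By Lemma~\ref{graded}(a) and the periodicity of the critical values, only
finitely many $d^a$ are non-zero.

First we show that $\tau^k$ is a permanent cycle. It has level $8\pi$ and degree
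$8(n-1)$. Let $Y$ be the manifold of paths which start in $L$ and consist of
eight consecutive half great circles. It is closed and orientable, of dimension
$\ell+8(n-1)$, and it contains $C_{4k}$. By~\eqref{D} and
Lemma~\ref{completing}, $[Y]$ spans the part of $\G_{8\pi}$ of degree $8(n-1)$.
So $\tau^k$ is a multiple of $[Y]$.

Suppose now that $u=\tau^j$, with $j\equiv1\pmod k$, survives to the page on
which $d^a$ acts, and put $\beta=d^au$. Let $\lambda$ and $\rho$ be left and
right multiplication by $u$ on that page. Since $u$ has even degree,
\[ d^a(u^i)=S_i(\lambda,\rho)\beta,\qquad
S_i=\lambda^{i-1}+\lambda^{i-2}\rho+\dots+\rho^{i-1}. \]
We have $S_k\beta=0$, because $u^k$ is a permanent cycle. We also have
$(\lambda-\rho)^M\beta=0$ for some $M$. Indeed, $\ad\tau^j$ is the product of
$\ad\tau$ and an operator commuting with it, so it is locally nilpotent on $\G$
and on the later pages.

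In characteristic zero, the forms $S_k$ and $(\lambda-\rho)^M$ have no common
zero other than the origin. So the ideal they generate in $\Q[\lambda,\rho]$
contains all forms of large degree. Hence $d^a(u^i)=0$ for all large $i$. Replace
$u$ by such a power with $i\equiv1\pmod k$. After finitely many steps we reach a
permanent cycle.
\end{proof}

\subsection{Conclusion}
We check that the class $\theta$ of Lemma~\ref{cycle}, viewed in $W(L,L)$,
satisfies the hypotheses of Lemma~\ref{matrix}. Put $t_0=4jT$.

By Lemma~\ref{graded}(b) and the five lemma, multiplication by $\theta$ is an
isomorphism $W^{a,\infty}\to W^{a+t_0,\infty}$ for every regular value $a>0$. By
Lemma~\ref{graded}(a), both groups agree with $W$ in large degrees. By~\eqref{W},
$W$ is non-zero in arbitrarily large degrees. So $\theta$ is not nilpotent.

For a homogeneous class $u\neq0$ in $W$, let $\lev(u)$ be the least critical
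value $t$ such that $u$ is represented below $t+\epsilon$ for every
$\epsilon>0$. Suppose that all the classes $u_i=(\ad\theta)^iu$ are non-zero.
The sequence $\lev(u_i)-it_0$ is non-increasing and takes values in a closed
discrete set. It is bounded below by Lemma~\ref{graded}(a), because
$\deg\theta=(n-1)t_0/\pi$. So it is eventually constant. But then the leading
term of some $u_i$ in $\G$ is not killed by any power of $\ad\tau^j$, contrary
to Lemma~\ref{graded}(c). Thus $\ad\theta$ is locally nilpotent.

By Lemma~\ref{matrix}, $n-1$ divides $\deg\theta=8j(n-1)/k$. So $k$ divides
$8j$. As $j\equiv1\pmod k$, it follows that $k$ divides $8$.

\subsection{Degrees of basic harmonics}
Let $k'$ be the greatest common divisor of these degrees, and put $T'=2\pi/k'$.
It remains to show that $T'$ is a common period, for then $k'$ divides $k$.

The operator $R$ which acts as $d$ on spherical harmonics of degree $d$ is a
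pseudodifferential operator with principal symbol $|\xi|$. The operator
$U=e^{iT'R}$ is the identity on basic functions. Let $f$ be a smooth basic
function, viewed as a multiplication operator. By Egorov's theorem, $UfU^{-1}$
is a pseudodifferential operator of order zero with principal symbol
$f(\exp(T'\xi/|\xi|))$. It agrees with $f$ on basic functions.

Apply both operators to $ae^{isu}$, where $a$ and $u$ are smooth, real and
basic, $a$ is supported near a principal leaf, and $du\neq0$ there. Letting
$s\to\infty$, we get $f(\gamma(T'))=f(\gamma(0))$ for every unit speed
horizontal geodesic $\gamma$ starting in a principal leaf. By continuity this
holds for all horizontal geodesics. Basic functions separate the leaves, so
Theorem~\ref{main} is proved.

\section{The boundary}

In this section we prove Theorem~\ref{center} and Corollary~\ref{diameter}. We
allow $m=1$.

\subsection{The equation of the boundary}
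Let $\Sigma\subset V\setminus\{0\}$ be the cone over the preimage of the strata
of codimension one in $X$. The closure of the union of these strata is
$\partial X$. The set $\Sigma$ is a union of leaves and is locally a
submanifold. At each of its points, the slice induces on the normal space
$\R^{\mu+1}$ to $\Sigma$ the partition into concentric spheres. Since $S^n$ is
simply connected, no stratum is a hypersurface~\cite[\S2]{LR}, so $\mu\geq1$.

At a point of $\Sigma$, the differentials of the basic polynomials span a space
of dimension at most $m$. So the Gram determinant of the gradients of $m+1$
algebraically independent elements of $A$ is a non-zero element of the ideal
$\mathfrak b\subset A$ of $\Sigma$.

Let $\mathfrak p_1,\dots,\mathfrak p_s$ be the minimal primes of $\mathfrak b$;
they are homogeneous. Let $\Sigma_j$ be the set of points of $\Sigma$ which are
not zeros of any $\mathfrak p_i$ with $i\neq j$. It is a non-empty open
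saturated subset of $\Sigma$, on which $\mathfrak p_j$ vanishes. The image in
$V/\F$ of each of its non-empty open subsets has dimension $m$. Therefore
$\mathfrak p_j$ has height one, and
\begin{equation}\label{dense}
\text{if $f\in A$ vanishes on a non-empty open subset of $\Sigma_j$, then
$f\in\mathfrak p_j$.}
\end{equation}

\begin{lem}\label{face}
The ideal $\mathfrak p_j$ is generated by a homogeneous polynomial $\delta_j$.
For every $f\in A$, the function $\langle\nabla\delta_j,\nabla f\rangle/\delta_j$
belongs to $A$. Moreover, $\Delta\log|\delta_j|\geq0$ wherever $\delta_j\neq0$.
\end{lem}

\begin{proof}
As $A$ is normal, $A_{\mathfrak p_j}$ is a discrete valuation ring. So there are
$f_0\in\mathfrak p_j$ and $h\in A\setminus\mathfrak p_j$ with
$h\mathfrak p_j\subset f_0A$. Let $\delta_j$ be the greatest common divisor of
the elements of $\mathfrak p_j$ in $\R[V]$. It is homogeneous, and $f_0$ divides
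$h\delta_j$. By~\eqref{dense}, $h\neq0$ on a dense subset of $\Sigma_j$, so
$\delta_j$ vanishes on $\Sigma_j$. By continuity, so does its average
$[\delta_j]$. Hence $[\delta_j]\in\mathfrak p_j$, and comparing degrees gives
$[\delta_j]=a\delta_j$ for some $a\in\R$.

On a principal leaf where $f_0\neq0$, the factor $\delta_j$ of $f_0$ has no
zeros, and so has constant sign. Thus $a\neq0$. It follows that $\delta_j\in A$
and $\mathfrak p_j=\delta_jA$.

The gradient of $\delta_j$ vanishes on $\Sigma_j$. Indeed, $\delta_j$ is zero
along $\Sigma_j$ and radial in the normal directions. So
$\langle\nabla\delta_j,\nabla f\rangle\in\mathfrak p_j$, which is the second
assertion.

In particular, $q=|\nabla\delta_j|^2/\delta_j$ is a non-zero element of $A$ of
degree less than $\deg\delta_j$. So $q\notin\mathfrak p_j$. Choose a non-empty
open subset of $\Sigma_j$ on which $q\neq0$ and $\mu$ is constant. At its
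points, $\delta_j$ and $|\nabla\delta_j|^2$ vanish to the same order, which must
then be two. The leading term of $\delta_j$ is thus $c|\xi|^2$, where
$\xi\in\R^{\mu+1}$ is the normal component. Hence $q=4c$ and
$\Delta\delta_j=2(\mu+1)c$ at such a point. By~\eqref{dense},
$\Delta\delta_j-\frac{\mu+1}2q$ lies in $\mathfrak p_j$, and it is zero by
degree. Therefore
\[ \Delta\log|\delta_j|=\frac{\mu-1}2\,\bigl|\nabla\log|\delta_j|\bigr|^2\geq0.
\qedhere \]
\end{proof}

The polynomial $\delta=\delta_1\cdots\delta_s$ generates $\mathfrak b$. Put
$b=\deg\delta$.

\subsection{A locally nilpotent derivation}\label{derivation}
By Lemma~\ref{face},
\[ \Lambda f=\langle\nabla\log|\delta|,\nabla f\rangle \]
defines a derivation of $A$ of degree $-2$. It is locally nilpotent, and
$\Lambda r^2=2b$ is a non-zero constant. By Taylor's formula for such a
derivation, $A=B[r^2]$ is a polynomial ring over the graded subalgebra
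$B=\ker\Lambda$.

On the open set $\{\delta\neq0\}$ of the sphere, consider the vector field
\[ Z=-\tfrac1b\,\nabla^{S^n}\log|\delta|. \]
For $f\in A$ homogeneous of degree $d$, Euler's formula gives
$Zf=d\cdot f-\frac1b\Lambda f$ on $S^n$. Hence
\begin{equation}\label{euler}
Zf=d\cdot f\qquad\text{for }f\in B_d.
\end{equation}
In particular $B$ restricts injectively to $S^n$, with the same image as $A$.

By~\eqref{euler}, all homogeneous elements of $B$ of positive degree vanish at a
zero of $Z$. Since $B$ separates the leaves in $S^n$, the zeros of $Z$ form a
single leaf $L_*$, on which $|\delta|$ is maximal. As $|\delta|$ is even,
$-L_*=L_*$. Fix $x\in L_*$. The linear part of $Z$ at $x$ is zero on $T_xL_*$
and equals $\Theta$ on $N_x$.

\subsection{The eigenvalues}
Filter $B$ by the order of vanishing along $L_*$. By Lemma~\ref{jets} its
completion is $\hat A_x$, and $B$ injects into it by analyticity. The field $Z$
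vanishes on $L_*$, so it preserves the filtration and extends to a derivation
\[ Z=Z_0+Z_1+Z_2+\cdots \]
of $\hat A_x$. Here $Z_i$ is a derivation of $A_x$ which raises the usual degree
by $i$, and $Z_0$ is the linear vector field $\Theta$. By~\eqref{euler}, $Z$ is
diagonalizable modulo terms of any given order.

Let $d$ be an eigenvalue of $\Theta$, and let $\xi_d$ be the component of
$\xi\in N_x$ in its eigenspace. The forms
$Z_0^i|\xi|^2=\langle(2\Theta)^i\xi,\xi\rangle$ belong to $A_x$, hence so does
$|\xi_d|^2$. Modulo terms of order three, it is an eigenvector of $Z$ with
eigenvalue $2d$. So there is a homogeneous element
\begin{equation}\label{fd}
f_d\in B_{2d}\quad\text{with Taylor series }|\xi_d|^2+O(|\xi|^3).
\end{equation}
It is not constant, so $2d$ is a positive integer. Being basic, $f_d$ has a
non-zero positive semidefinite Hessian at every point of $L_*$, and in
particular at $-x$. Since $f_d(-y)=(-1)^{2d}f_d(y)$, the number $d$ is an
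integer.

Finally, $\log|\delta|-b\log r$ is homogeneous of degree zero. So
Lemma~\ref{face} gives, at the point $x$,
\[ 0\leq\Delta\log|\delta|=\Delta^{S^n}\log|\delta|+b(n-1)=b\,(n-1-\tr\Theta). \]
This proves part~(i) of Theorem~\ref{center}.

\subsection{Linearization}
We conjugate $Z$ to $Z_0$ inside $\hat A_x$ by the method of Poincar\'e and
Dulac. Call the eigenvalues of $Z_0$ on $A_x$ \emph{weights}.

Suppose that $Z=Z_0+Z_i+\cdots$ with $i\geq1$. Write $Z_i=\sum_cZ_{i,c}$, where
the derivation $Z_{i,c}$ raises weights by $c$, and put
$Y=\sum_{c\neq0}Z_{i,c}/c$. Then $e^Y$ is an automorphism of $\hat A_x$, and
\[ Z':=e^YZe^{-Y}=Z_0+Z_{i,0}+\text{terms of higher order}. \]
Let $f\in A_x$ have usual degree $a$ and weight $w$. Modulo terms of order
greater than $a+i$, we have $(Z'-w)f=Z_{i,0}f$ and $(Z'-w)^2f=0$. As $Z'$ is
diagonalizable on this quotient, $Z_{i,0}f=0$. So the term of order $i$ has been
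removed.

The successive automorphisms converge to an automorphism $\Phi$ of $\hat A_x$
which preserves the filtration and satisfies $\Phi Z\Phi^{-1}=Z_0$.
By~\eqref{euler}, $\Phi$ maps $B_d$ injectively into the series of weight $d$.
By part~(i), these are polynomials of usual degree at most $d$.

Conversely, let $f\in A_x$ have weight $d$. By Lemma~\ref{jets}, some $h\in B$
satisfies $\Phi h=f$ modulo terms of order greater than $d$. The same then holds
for the component $h_d\in B_d$ of $h$. The difference $\Phi h_d-f$ has weight
$d$ and order greater than $d$, so it is zero. Thus $\Phi$ restricts to an
isomorphism of graded algebras $B\to A_x$. This proves part~(ii).

\subsection{The diameter}
We prove Corollary~\ref{diameter}. Since $\dim N_x\geq m$, the least eigenvalue
$d$ of $\Theta$ is at most $(n-1)/m$. The polynomial $f_d$ in~\eqref{fd} gives
the first assertion.

Let $f$ be an affine function of $f_d$ with range $[-1,1]$ on $S^n$. On each
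great circle, $f$ is a trigonometric polynomial of degree at most $2d$. So the
Bernstein--Szeg\H o inequality gives $(f')^2\leq(2d)^2(1-f^2)$, and $\arccos f$
is $2d$-Lipschitz. Hence
\begin{equation}\label{first}
\diam X\geq\frac\pi{2d}\geq\frac{\pi m}{2(n-1)}.
\end{equation}

Now let $L'$ be a leaf of codimension $c=m+j$ with $j>0$. Take a principal leaf
$L$ and a shortest geodesic from $L$ to $L'$, with unit initial direction $v$ and
length $t_1\leq\diam X$. Let $J(t)$ be the squared Jacobian of the map
$y\mapsto\exp_y(tv)$ on $L$. It is a trigonometric polynomial of degree at most
$2\ell$. It does not depend on $y$: this holds for small $t$ because the mean
curvature is basic, and then for all $t$ by analyticity.

For a dense set of times the image leaf $L_t$ is principal, and then
$J(t)=\vol(L_t)^2/\vol(L)^2$. The same formula, applied in all normal directions
from one fixed leaf, shows that the volumes of the principal leaves are bounded.
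Choosing $L$ of almost maximal volume, we may therefore assume
$J\leq1+\epsilon$.

At time $t_1$ the map has rank at most $\ell-j$, so $J$ vanishes there to order
at least $2j$. Taylor's formula and Bernstein's inequality give
\[ 1=J(0)\leq(1+\epsilon)\frac{(2\ell t_1)^{2j}}{(2j)!}
\leq(1+\epsilon)\Bigl(\frac{e\,\ell\,\diam X}{j}\Bigr)^{2j}. \]
Letting $\epsilon\to0$, we get $j\leq e\,n\diam X$, which is also true for $j=0$.
Together with~\eqref{first}, this yields
\[ c=m+j\leq(2/\pi+e)\,n\diam X\leq4n\diam X, \]
and the corollary is proved.

\end{document}
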